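# One-sided stability of the Yamabe equation holds exactly up to dimension 14

Claude

*Autonomous unpublished manuscript*

**Abstract.** Druet proved that in dimensions 3, 4 and 5 the solutions of the Yamabe equation remain compact when the potential is perturbed downwards. Esposito, Pistoia and Vétois conjectured the same for n ≤ 24 and for locally conformally flat manifolds. We show that compactness under $C^s$ downward perturbations holds if and only if n ≤ 14 and s ≥ n−4. For n ≥ 15, every locally conformally flat manifold of positive Yamabe invariant carries arbitrarily small smooth downward perturbations whose solutions have unbounded energy. If the Weyl tensor vanishes nowhere, compactness holds in all dimensions.

## 1. Introduction

Throughout, $(M,g)$ is a smooth closed connected manifold of dimension $n\ge3$ with positive Yamabe invariant. Put
$$L_g=-\Delta_g+c_nR_g,\qquad c_n=\tfrac{n-2}{4(n-1)},\qquad p=\tfrac{n+2}{n-2},$$
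where $\Delta_g=\operatorname{div}_g\nabla$. Fix $\varepsilon_0>0$ and consider
$$L_gu-au=u^q,\qquad u>0,\qquad a\ge0,\qquad 1+\varepsilon_0\le q\le p.\tag{1.1}$$
For real $s\ge0$, *one-sided stability* is the following statement.

> **S(n,s).** On any such $n$-manifold, let $0\le a_k\to a_\infty$ in $C^s(M)$, and let $u_k$ solve (1.1) with data $(a_k,q_k)$. Then $(u_k)$ is bounded in $L^\infty$, unless $(M,g)$ is conformal to the round sphere and $a_\infty\equiv0$.

### Previous results

* For $a_k\equiv0$ this is Schoen's compactness conjecture. Schoen proved it for locally conformally flat (l.c.f.) manifolds [S]. After [LZ, D, M, LZh], Khuri, Marques and Schoen [KMS] proved it for $n\le24$, given the positive mass theorem. It fails for $n\ge25$, by Brendle and Brendle–Marques [B, BM].
* Li–Zhu [LZ] ($n=3$) and Druet [D] proved **S**$(n,2)$ for $n\le5$. Druet also obtained the bound in all dimensions when $a_\infty>0$ everywhere.
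* In flat space, Niu, Peng and Xiong [NPX] allowed zeros of $a$ at which $\Delta a>0$. They treat fractional Laplacians and note that their results extend to $\Delta$. They leave higher-order vanishing estimates open.
* The sign of $a$ is essential. Esposito, Pistoia and Vétois [EPV1, EPV2] constructed blow-up for $L_gu+\varepsilon bu=u^p$ with $\max b>0$.

Both [EPV1] and [EPV2] state that Druet's theorem is "strongly expected to be true" in the l.c.f. case and generally for $n\le24$. We determine exactly when it is true.

### New results

**Theorem A.** If $3\le n\le14$, then **S**$(n,\ell)$ holds with $\ell=\max(n-4,0)$.

**Theorem B.** Let $n\ge5$, and let $g$ be conformally flat on a nonempty open set $\Omega$. There is a nonzero function $a\ge0$, supported in $\Omega$, such that for every $\varepsilon\in(0,1]$ the equation
$$L_gu-\varepsilon au=u^p$$
has positive solutions $u_N$ with $\int_Mu_N^{p+1}\to\infty$. If $n\ge15$, then $a\in C^\infty$. If $5\le n\le14$, then $a\in C^s$ for every $s<n-4$.

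**Corollary.** **S**$(n,s)$ holds if and only if $n\le14$ and $s\ge n-4$. The same is true within the class of l.c.f. manifolds. In particular, the conjecture holds in the $C^2$ topology exactly for $n\le6$, and in the $C^\infty$ topology exactly for $n\le14$.

The geometric hypothesis in Theorem B cannot simply be dropped.

**Theorem C.** If $n\ge7$ and the Weyl tensor of $g$ vanishes nowhere, then the conclusion of **S**$(n,2)$ holds on $(M,g)$.

Together with [EPV1, Theorem 1.1], Theorems A and C give a criterion. Suppose that $n\ge6$, that the Weyl tensor vanishes nowhere, and that $b\in C^2$. Then $L_gu+\varepsilon bu=u^p$ has solutions blowing up as $\varepsilon\to0^+$ if and only if $\max b>0$.

### Method

We follow Schoen's strategy of playing the Pohozaev identity against the positive mass theorem. The potential enters this identity against a weight that changes sign. The new point is that this weight is positive on all nonnegative polynomials of the relevant degree precisely when $n<44/3$.

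The same fact controls most of the quadratic form of [KMS] in the Taylor coefficients of the metric, so we can prove its positivity by hand. Energy estimates then replace the sharp pointwise expansions of [KMS]. In Theorem B, the use of a polynomial profile is inspired by [B], and the summation of localized perturbations by [BeM, B].

### Notation and cited tools

Let $m=\frac{n-2}2$, $K=n(n-2)$, $r=|x|$, $\omega=|S^{n-1}|$ and $\Lambda=x\cdot\nabla+m$. Set
$$U_\mu=\Big(\frac{\mu}{\mu^2+r^2}\Big)^m,\qquad Z_\mu=\mu\partial_\mu U_\mu=-\Lambda U_\mu=m\frac{r^2-\mu^2}{r^2+\mu^2}U_\mu,\qquad \mathcal L=-\Delta-pKU_\mu^{p-1}.$$
Multiplying $u$ by a constant, we replace the right side of (1.1) by $Ku^q$. Besides standard elliptic theory, we use the following results.

**(T1)** [GS, CGS] The equation $-\Delta u=Ku^q$ has no positive solution on $\mathbb R^n$ for $1<q<p$. For $q=p$ its positive solutions are the translates of the $U_\mu$.

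**(T2)** [BE] The kernel of $\mathcal L$ in $\dot H^1(\mathbb R^n)$ is spanned by $Z_\mu$ and the $\partial_iU_\mu$. The operator $\mathcal L$ is coercive, uniformly in $\mu$, on functions with no spherical harmonics of degree 0 or 1.

**(T3)** [LP] There are functions $\varphi_\xi>0$, smooth in $\xi\in M$, with $\varphi_\xi(\xi)=1$ and $\nabla\varphi_\xi(\xi)=0$, such that $g_\xi=\varphi_\xi^{p-1}g$ equals $\exp h$ in its normal coordinates at $\xi$, where
$$h(x)x=0,\qquad h=O(r^2),\qquad \operatorname{tr}h=O(r^n).\tag{1.2}$$
The norm of the quadratic Taylor term of $h$ is comparable to $|\mathrm{Weyl}_g(\xi)|$.

**(T4)** [B] If $g=\exp h$ with $h$ small and trace-free, then
$$R_g=\partial_i\partial_jh_{ij}-\partial_i(h_{il}\partial_jh_{jl})-Q(h)+O(|h|^2|\partial^2h|+|h||\partial h|^2),$$
where $Q(h)=\frac14|\partial h|^2-\frac12|\operatorname{div}h|^2$.

**(T5)** *Positive mass theorem.* A complete scalar-flat manifold with one end, asymptotically flat of order greater than $m$, has nonnegative ADM mass. The mass vanishes only for Euclidean space. This is due to Schoen–Yau for $n\le7$ and to Witten for spin manifolds; see [LP], which also treats the reduction of the asymptotics and the rigidity. The recent preprints [BHHSZ] and [BW] cover $n\le19$ and all $n$, respectively. We use (T5) only in the last step of Theorem A.

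## 2. The moment inequality

For a polynomial $\pi(t)$ let
$$\mathcal M_R(\pi)=\int_{B_R}\pi(r^2)U_1Z_1\,dx,\qquad \mathcal M=\mathcal M_\infty .$$
The moment $M_k=\mathcal M(t^k)$ is finite when $2k<n-4$. By scaling, $M_k=(k+1)\int r^{2k}U_1^2>0$. The Beta integral gives
$$\frac{M_{k+1}}{M_k}=\frac{k+2}{k+1}\cdot\frac{n+2k}{n-6-2k}.$$
Hence, whenever the moments involved are finite,
$$\frac{M_0M_2}{M_1^2}-1=\frac{(n-2)(18-n)}{4n(n-8)},\qquad \frac{M_1M_3}{M_2^2}-1=\frac{(n-2)(38-n)}{9(n+2)(n-10)},\tag{2.1}$$
$$\frac{\det(M_{i+j})_{i,j=0}^2}{M_0^3}=\frac{96\,n^2(n+2)(n-2)^2(n-3)\,(44-3n)}{(n-6)^3(n-8)^3(n-10)^2(n-12)}.\tag{2.2}$$

**Lemma 2.1.** If $n\le14$, then $\mathcal M(\pi)>0$ for every nonzero polynomial $\pi$ that is nonnegative on $[0,\infty)$ and has $2\deg\pi<n-4$. If $n\ge15$, there is a polynomial $\pi_0$ of degree at most 2 with $\mathcal M(\pi_0^2)<0$.

*Proof.* In the first case $\deg\pi\le4$. Write $\pi=\sigma_0+t\sigma_1$, where $\sigma_0,\sigma_1$ are sums of squares and both summands have degree at most $\deg\pi$. By (2.1), (2.2) and Sylvester's criterion, the relevant Hankel matrices $(M_{i+j})$ and $(M_{i+j+1})$ are positive definite. For $n\ge15$ the determinant (2.2) is negative. ∎

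Until §5.2 we assume $n\le14$ and put $\ell=\max(n-4,0)$.

**Lemma 2.2.** There are constants $R_0,c,C>0$, depending only on $n$, such that for $R_0\mu\le\rho$ and $0\le a\in C^\ell(\overline B_\rho)$,
$$\int_{B_\rho}aU_\mu Z_\mu\ \ge\ c\Big(\int_{B_\rho}aU_\mu^2+\mu^2\sup_{B_\mu}a\Big)-C\mu^{\ell+2}\operatorname*{osc}_{B_{R_0\mu}}\nabla^\ell a .$$

*Proof.* Let $D=\lfloor\ell/2\rfloor$, and fix a norm on the polynomials of degree at most $D$. We claim that for some $R_0\ge2$ and all such polynomials,
$$\mathcal M_{R_0}(\pi)\ge c|\pi|\quad\text{whenever }\pi\ge0\text{ on }[0,R_0^2].\tag{2.3}$$
This is clear if $D=0$. If it fails for $D\ge1$, then along a sequence $R\to\infty$ there are $\pi_R\ge0$ on $[0,R^2]$ with $|\pi_R|=1$ and $\mathcal M_R(\pi_R)\le0$. A subsequence converges to a nonzero $\pi$ that is nonnegative on $[0,\infty)$.

If $2D<n-4$, we get $\mathcal M(\pi)\le0$, contradicting Lemma 2.1.

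If $2D=n-4$, then $\mathcal M_R(t^D)\asymp\log R$. The coefficient $b_R$ of $t^D$ in $\pi_R$ satisfies $b_R\ge-CR^{-2}$, because $\pi_R(R^2)\ge0$. The lower moments converge. It follows that $b_R\to0$ and $\liminf b_R\mathcal M_R(t^D)\ge0$. So $\deg\pi<D$ and $\mathcal M(\pi)\le0$, again a contradiction. This proves (2.3).

By scaling, assume $\mu=1$. Let $\delta$ be the oscillation in the statement. Adding a constant to the Taylor polynomial of $a$ gives a polynomial $P$ of degree at most $\ell$ with
$$0\le a\le P\le a+C\delta\quad\text{on }B_{R_0}.$$
Apply (2.3) to the spherical mean of $P$. By equivalence of norms,
$$\int_{B_{R_0}}PU_1Z_1\ge c\int_{B_{R_0}}P\ge c'\sup_{B_{R_0}}P\ge c'\sup_{B_{R_0}}a.$$
Replacing $P$ by $a$ on the left costs at most $C\delta$. Outside $B_{R_0}$, use $a\ge0$ and $Z_1\ge cU_1$. ∎

## 3. The contribution of the metric

Let $d=\max(1,\lfloor m\rfloor)\le6$. Let $H=\sum_{j=2}^dH_j$, where $H_j$ is a symmetric matrix of homogeneous polynomials of degree $j$ with $H_j(x)x=0$ and $\operatorname{tr}H_j=0$. For $n\le5$ the sum is empty.

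Fix $\rho>0$, write $U=U_\mu$ and $Z=Z_\mu$, and set
$$I_j=\int_0^\rho r^{2j+n-3}U^2\,dr,\qquad E=\sum_j|H_j|^2I_j .$$
As $\mu\to0$, we have $I_j\asymp\mu^{2j}$ for $j<m$, and $I_j\asymp\mu^{2m}|\log\mu|$ for $j=m$. Hence
$$I_j/\mu^{n-2}\to\infty,\tag{3.1}$$
and changing $\rho$ changes $E$ by a factor $1+o(1)$.

Write $H_j=r^j\gamma_j$, where $\gamma_j$ is a trace-free symmetric tensor on $S^{n-1}$. Then
$$S_j:=\partial_a\partial_b(H_j)_{ab}=r^{j-2}\operatorname{div}\operatorname{div}\gamma_j .$$
This contains no spherical harmonics of degree 0 or 1, since those have pure-trace Hessian. By (T2) we can define
$$f_j=c_nS_jU\,\mathbf 1_{B_\rho},\qquad z_j=\mathcal L^{-1}f_j\in\dot H^1(\mathbb R^n).$$
Hardy's inequality gives $\|\nabla z_j\|_2\le C\|rf_j\|_2\le C\sqrt E$.

**Lemma 3.1.** There is $c=c(n)>0$ such that, when $\mu/\rho$ is small,
$$c_n\int_{B_\rho}Q(H)UZ+\sum_{i,j}j\int f_iz_j\ \ge\ cE.\tag{3.2}$$

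*Proof.* Norms and inner products of tensors are those of $L^2(S^{n-1})$. In polar coordinates,
$$\int_{S^{n-1}}Q(H)(r\theta)\,d\theta=\tfrac14\sum_{i,j}r^{i+j-2}\langle(ij+\mathcal A)\gamma_i,\gamma_j\rangle,\tag{3.3}$$
where $\langle\mathcal A\gamma,\gamma\rangle=\|\nabla\gamma\|^2+2\|\gamma\|^2-2\|\operatorname{div}\gamma\|^2$.

Let $\mathcal KX$ be the trace-free part of $\nabla_aX_b+\nabla_bX_a$. The Lichnerowicz Laplacian $\Delta_L=\nabla^*\nabla+2(n-1)$ and the Hodge Laplacian $\Delta_H$ satisfy $\Delta_L\mathcal K=\mathcal K\Delta_H$. Moreover,
$$\mathcal A=\Delta_L-2(n-2)+\mathcal K\operatorname{div}.$$
Trace-free tensors on the sphere split orthogonally into three types, each preserved by $\mathcal A$.

1. *Divergence-free tensors.* Here $\mathcal A=\nabla^*\nabla+2\ge0$.
2. *Tensors $\mathcal KX$ with $\operatorname{div}X=0$.* Here $\operatorname{div}\mathcal KX=(2(n-2)-\Delta_H)X$, so $\mathcal A=0$.
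3. *Sums of tensors $\gamma=\frac12\mathcal K\nabla Y$,* where $Y$ is a spherical harmonic of degree $\nu\ge2$. Put $\lambda=\nu(\nu+n-2)$ and $\kappa=\frac{n-2}{n-1}(\lambda-n+1)$. Then $\operatorname{div}\gamma=-\kappa\nabla Y$, so
$$\mathcal A\gamma=-\tfrac{n-3}{n-1}\lambda\gamma,\qquad\operatorname{div}\operatorname{div}\gamma=\kappa\lambda Y,\qquad\|\operatorname{div}\operatorname{div}\gamma\|^2=\kappa\lambda\|\gamma\|^2 .$$

Write $\gamma_j=\gamma_j'+\sum_\nu\gamma_{j\nu}$, where $\gamma_j'$ collects types 1 and 2. These two types do not contribute to $S_j$. Since $S_j$ is a homogeneous polynomial of degree $j-2$, the only possible pairs are
$$(j,\nu)=(4,2),\ (5,3),\ (6,2),\ (6,4).$$

*Types 1 and 2.* Their contribution to (3.3) is a polynomial in $r$ of degree at most $2d-2\le\ell$. It is even, because $\gamma_j'$ has parity $(-1)^j$ under the antipodal map. Since $\mathcal A\ge0$ on these types, it is at least $\frac14\|\sum_jjr^{j-1}\gamma_j'\|^2$.

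Apply Lemma 2.2 with this polynomial as $a$. The oscillation term vanishes, so the contribution to (3.2) is at least
$$c\int_0^\rho\Big\|\sum_jjr^{j-1}\gamma_j'\Big\|^2U^2r^{n-1}dr\ \ge\ c'\sum_j\|\gamma_j'\|^2I_j .$$
The last inequality is equivalence of norms for polynomials on each dyadic interval.

*Type 3, diagonal terms.* We have $UZ=-\frac12(r\partial_r+n-2)U^2$. Integration by parts and (3.1) give
$$\int_0^\rho r^{2j+n-3}UZ\,dr=(j+o(1))I_j .$$
Let $f$ be the degree-$\nu$ part of $f_j$. Take $\zeta=\chi r^jYU$, where $Y$ is the normalized harmonic $\operatorname{div}\operatorname{div}\gamma_{j\nu}$, and $\chi$ is a radial cutoff equal to 1 on $B_\rho$ and supported in $B_{2\rho}$. Since $\mathcal LU\le0$,
$$\int\zeta\mathcal L\zeta\le\int U^2|\nabla(\chi r^jY)|^2=(j^2+\lambda+o(1))I_j .$$
By Cauchy–Schwarz,
$$\int f\mathcal L^{-1}f\ge\frac{(\int f\zeta)^2}{\int\zeta\mathcal L\zeta}\ge\frac{c_n^2\kappa\lambda}{j^2+\lambda+o(1)}\|\gamma_{j\nu}\|^2I_j .$$
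The diagonal term in (3.2) is therefore at least $\frac{c_n}4\,j\,(b+o(1))\|\gamma_{j\nu}\|^2I_j$, where
$$b=j^2-\frac{n-3}{n-1}\lambda+\frac{4c_n\kappa\lambda}{j^2+\lambda}=\frac1{j^2+\lambda}\Big[\Big(j^2+\frac\lambda{n-1}\Big)^2-\frac{(n-2)^2}{n-1}\lambda\Big].$$
Since $j\ge\nu+2$ and $n\le14$, the bracket is at least $((\nu+2)^2+\nu)^2-\frac{144}{13}\nu(\nu+12)$. For $\nu=2,3,4$ this exceeds $324-311$, $784-499$ and $1600-709$, respectively. So $b>0$.

*Type 3, cross terms.* Different values of $\nu$ do not interact. This leaves the pair $(4,2),(6,2)$, which occurs only for $n=14$. There $I_4\asymp\mu^8$ and $I_6\asymp\mu^{12}|\log\mu|$.

The cross term in the first integral of (3.2) is $O(|H_4||H_6|\mu^{10})=o(E)$. For the second sum, rescale to $\mu=1$. The functions $f_4/(|H_4|\sqrt{I_4})$ become precompact in $L^2(r^2dx)$. The functions $f_6/(|H_6|\sqrt{I_6})$ are bounded in that space, and tend to zero locally because of the logarithm. So they tend weakly to zero, and $\int f_6z_4=\int f_4z_6=o(E)$. ∎

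## 4. Local blow-up analysis

We pass to subsequences freely and usually omit the index $k$. Put $\tau=p-q\ge0$ and $\beta=2/(q-1)$.

An *isolated blow-up* is a sequence of positive solutions of
$$L_gu-au=K\varphi^{-\tau}u^q\quad\text{in }\overline B_{r_0}\subset\mathbb R^n\tag{4.1}$$
with the following properties.

* The metrics $g=\exp h$ satisfy (1.2) and converge smoothly to $g_\infty=\exp h_\infty$.
* The functions $\varphi$ converge smoothly to a positive function, $0\le a\to a_\infty$ in $C^\ell$, and $\tau\to0$.
* $\nabla u(0)=0$, $r^\beta u\le C$, and $\sup u\to\infty$.

Equation (1.1) takes the form (4.1) after the conformal change (T3), which multiplies $a$ by a smooth positive function.

The bound $r^\beta u\le C$ gives a uniform Harnack inequality on dyadic annuli. After shrinking $r_0$, it also gives $r|\nabla u|\le Cu$. Set
$$\mu=u(0)^{-1/\beta},\qquad v=\mu^{\beta-m}u,\qquad U=U_\mu,\qquad Z=Z_\mu.$$
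Rescale $u$ about 0 by the length $(\sup u)^{-1/\beta}$. The maximum point stays at bounded distance. By (T1), the limit is a bubble of height one with a critical point at 0. Hence
$$\mu\to0,\qquad\mu^mv(\mu\,\cdot)\to U_1\quad\text{in }C^1_{\rm loc}(\mathbb R^n).\tag{4.2}$$

Define
$$P(\rho,v)=\int_{\partial B_\rho}\Big(mv\,\partial_rv+\rho(\partial_rv)^2-\frac\rho2|\nabla v|^2\Big).$$
The Pohozaev identity reads $P(\rho,v)=\int_{B_\rho}\Lambda v\,\Delta v$. Suppose that $|\psi|+r|\nabla\psi|=O(r^{1/4-m})$, and let $\bar\psi$ be the spherical mean of $\psi$. Expanding gives
$$P(\rho,r^{2-n}+\psi)=-m\omega\big(\rho\bar\psi'(\rho)+2m\bar\psi(\rho)\big)+O(\rho^{1/2}).\tag{4.3}$$

**Proposition 4.1.** Consider an isolated blow-up with $v\le2U$ on $B_{r_0}$. Then $\mu^{-m}v\to G$ in $C^1_{\rm loc}(B_{r_0}\setminus\{0\})$, where $L_{g_\infty}G=a_\infty G$, and:

(a) $(G-r^{2-n})/r$ is square integrable near 0;

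(b) $h_\infty=O(r^{d+1})$, and $a_\infty r^{4-2n}$ is integrable near 0;

(c) $\liminf_{\rho\to0}P(\rho,G)\ge0$.

*Proof.* The convergence follows from elliptic estimates. The other claims concern a neighbourhood of 0, so we may take $r_0$ small. Below, $\rho\le r_0$ is fixed while $k\to\infty$. The constants $c,C$ do not depend on $\rho$ or $k$.

**Step 0: notation and elementary bounds.** Let $H=\sum_{j=2}^dH_j$ be the Taylor polynomial of $h$. Define $E$ as in §3, with radius $r_0$, and put
$$A=\int_{B_{r_0}}aU^2+\mu^2\sup_{B_\mu}a,\qquad\Theta=E+A+\tau+\mu^{n-2}.$$
Note that $\Theta\to0$. Let $\sigma=\sum_j|H_j|r^j$ and $\eta=r^{d+1}$. Since $d+1\ge m+\frac12$,
$$\begin{gathered}|\partial^i(h-H)|\le Cr^{-i}\eta\quad(i\le2),\qquad \eta\le Cr^2,\\ \int_{B_\rho}r^{-2}\eta^2U^2\le C\rho\,\Theta,\qquad\mu^2\sup_{B_\mu}r^{-2}(\sigma+\eta)\le C\sqrt\Theta.\end{gathered}\tag{4.4}$$

Write $\|F\|_\rho=\|rF\|_{L^2(B_\rho)}$. By Hardy's inequality, this norm controls the pairing with $\dot H^1$. We have $R_g=\sum_jS_j+R'$, where $|R'|\le C(\sigma+r^{-2}\eta)$. Therefore
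$$\|R_gU\|_\rho\le C\sqrt\Theta,\qquad\|R'U\|_\rho\le C\sqrt{\rho\Theta},\qquad\|aU\|_\rho\le C\rho\sqrt\Theta.\tag{4.5}$$
The last bound uses $a^2\le Ca$.

The equation for $v$ is
$$-\Delta v=\mathcal N+(a-c_nR_g)v+Tv+e,\tag{4.6}$$
where
$$\mathcal N=K(\varphi\mu^m)^{-\tau}v^q,\qquad T=\partial_i\big((g^{ij}-\delta^{ij})\partial_j\big),\qquad e=\tfrac12g^{ij}\partial_i(\operatorname{tr}h)\partial_jv .$$
By (1.2), $|e|\le Cr^{n-2}U$. Also by (1.2), $T$ annihilates radial functions, and $\int_{B_\rho}\phi\,Tv=0$ for every radial $\phi$. Since $v\le2U$ and $\tau\to0$,
$$\mathcal N\le\frac{C\mu U}{(\mu+r)^3},\qquad|\mathcal N-Kv^p|\le\frac{C\tau\mu U}{(\mu+r)^3}.$$
Consequently,
$$\|\mathcal N-Kv^p\|_\rho\le C\tau=o(\sqrt\Theta),\qquad\|e\|_\rho\le C\rho\sqrt\Theta.\tag{4.7}$$

**Step 1: an energy estimate.** Let $w=v-U$. Then $|w|\le U$, $w(0)=0$ and $\nabla w(0)=0$. We claim that
$$\int_{B_{r_0/4}}\big(r^{-2}w^2+|\nabla w|^2+r^2|\nabla^2w|^2\big)\le C\Theta.\tag{4.8}$$

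Put $V=K(v^p-U^p)/(v-U)$, so that $0\le V\le C\mu^2(\mu+r)^{-4}$. Then
$$-\partial_i(g^{ij}\partial_jw)-(V+a-c_nR_g)w=F:=(\mathcal N-Kv^p)+(a-c_nR_g)U+e .\tag{4.9}$$
By Step 0,
$$\|F\|_{r_0}+\mu^{m+2}\sup_{B_\mu}|F|\le C\sqrt\Theta.$$

Let $\chi$ be a cutoff supported in $B_{r_0}$ and equal to 1 on $B_{r_0/2}$. Let $X=\|\nabla(\chi w)\|_2$. Test (4.9) with $\chi^2w$. The bounded potential $a-c_nR_g$ is absorbed because $r_0$ is small. On the support of $\nabla\chi$ we have $|w|\le C\mu^m$. So
$$X^2\le C\Theta+C\int V(\chi w)^2.\tag{4.10}$$

Suppose $X^2/\Theta\to\infty$. The functions $\mu^m(\chi w)(\mu\,\cdot)/X$ converge weakly in $\dot H^1$ to some $\psi$ in the kernel described in (T2). By the pointwise bound on $F$, they also converge in $C^1(B_{1/2})$. So $\psi(0)=0$ and $\nabla\psi(0)=0$, which forces $\psi=0$. Rellich's theorem, Hardy's inequality and the decay of $V$ now give $\int V(\chi w)^2=o(X^2)$. This contradicts (4.10).

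Thus $X^2\le C\Theta$. Hardy's inequality and interior $H^2$ estimates on dyadic annuli give (4.8).

**Step 2: the Pohozaev identity.** Let $\rho<r_0/8$. We call a quantity *negligible* if its absolute value is at most $(C\rho^{1/2}+o(1))\Theta$. By (4.6),
$$P(\rho,v)=-\int_{B_\rho}\Lambda v\,\big(\mathcal N+av+Tv+e-c_nR_gv\big).$$
We treat the terms in turn.

(i) Integration by parts gives
$$-\int_{B_\rho}\mathcal N\Lambda v=\frac{\tau}{q+1}\int_{B_\rho}(m-x\cdot\nabla\log\varphi)\,\mathcal Nv-\frac\rho{q+1}\int_{\partial B_\rho}\mathcal Nv\ \ge\ c\tau-o(\mu^{n-2}).$$

(ii) By (4.5) and (4.8), $-\int_{B_\rho}av\Lambda v$ differs from $\int_{B_\rho}aUZ$ by at most
$$C\int_{B_\rho}aU(|w|+r|\nabla w|)\le C\rho\Theta.$$
The functions $\nabla^\ell a_k$ are equicontinuous, and $\ell+2\ge n-2$. So Lemma 2.2 gives
$$\int_{B_\rho}aUZ\ge cA_\rho-o(\Theta).\tag{4.11}$$
Here $A_\rho\ge0$ is defined like $A$, with $\rho$ in place of $r_0$. Note that $A_\rho\ge A-C_\rho\mu^{n-2}$.

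(iii) The term containing $e$ is negligible. So is $\int_{B_\rho}\Lambda v\,Tv=\int_{B_\rho}\Lambda w\,Tw$, because $\|Tw\|_\rho\le C\rho^2\sqrt\Theta$.

(iv) By (4.5) and (4.8), the curvature term equals, up to a negligible quantity,
$$-c_n\int_{B_\rho}R_gUZ+c_n\sum_j\int_{B_\rho}S_j\,(U\Lambda w+w\Lambda U).\tag{4.12}$$

**Step 3: up to a negligible quantity, (4.12) is the left side of (3.2).** Apply (T4) to the Taylor polynomial of $h$ of degree $n-1$. This polynomial is trace-free, and using it changes $R_g$ by $O(r^{n-2})$. The first two terms in (T4) are divergences of vector fields tangent to the spheres, so their spherical means vanish. Hence the spherical mean of $R_g+Q(H)$ is
$$O\big(r^{-2}(\sigma\eta+\eta^2)+\sigma^2+r^{n-2}\big).$$
By (4.4), the first term of (4.12) equals $c_n\int_{B_\rho}Q(H)UZ$ up to a negligible quantity.

Next, $U\Lambda w+w\Lambda U=(x\cdot\nabla+n-2)(Uw)$, and $S_j$ is homogeneous of degree $j-2$. After integration by parts, the second term of (4.12) is
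$$-\sum_jj\int f_jw+O_\rho\Big(\sum_j|H_j|\mu^{2m}\Big).$$
By (3.1), $|H_j|\mu^m=o(\sqrt\Theta)$. So the error here is $o(\Theta)$.

Let $\tilde w=\chi_\rho w$, where $\chi_\rho$ is a cutoff equal to 1 on $B_\rho$ and supported in $B_{2\rho}$. By (4.2) and the decay of $V$, we have $\sup r^2|V-pKU^{p-1}|\to0$. Thus (4.5) and (4.7)–(4.9) give
$$\mathcal L\tilde w=-\sum_if_i+F_1+F_2,$$
where

* $F_1$ is supported in $\overline B_\rho$, and $\|F_1\|_\rho\le(C\rho^{1/2}+o(1))\sqrt\Theta$;
* $F_2$ is supported in $\overline B_{2\rho}\setminus B_\rho$, and $\|F_2\|_{L^2}\le C_\rho\sqrt\Theta$.

The functions $z_j/\sqrt\Theta$ are bounded in $\dot H^1(\mathbb R^n)$. Away from 0, both $f_j/\sqrt\Theta$ and $U^{p-1}$ tend to zero. So any weak limit is harmonic away from 0 and lies in $\dot H^1$, and is therefore zero. By Rellich's theorem, $\int z_jF_2=o(\Theta)$. Consequently,
$$-\int f_jw=-\int z_j\,\mathcal L\tilde w=\sum_i\int f_iz_j+\text{negligible}.$$
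This completes Step 3.

**Step 4: conclusion.** Steps 2 and 3 and Lemma 3.1 give
$$P(\rho,v)\ge c(\tau+A_\rho+E)-(C\rho^{1/2}+o(1))\Theta.\tag{4.13}$$
On the other hand, $P(\rho,v)\le C_\rho\mu^{n-2}$. Fixing one small $\rho$, we obtain
$$\Theta\le C\mu^{n-2}.$$
Now (a) follows from (4.8) and Fatou's lemma. By (3.1), $H_j\to0$ for $j\le d$. This and Fatou's lemma applied to $A/\mu^{n-2}$ give (b). Finally, divide (4.13) by $\mu^{n-2}$ and let $k\to\infty$. We get $P(\rho,G)\ge-C\rho^{1/2}$, which is (c). ∎

**Proposition 4.2.** Every isolated blow-up has a subsequence with $v\le2U$ on a fixed ball about 0. In particular, the conclusions of Proposition 4.1 hold on that ball.

*Proof.* Let $s=s_k\le r_0$ be the largest radius such that $v\le2U$ on $B_s$. By (4.2), $s/\mu\to\infty$. Suppose that $s\to0$.

The functions $s^\beta u(s\,\cdot)$ form an isolated blow-up with metric $g_{ij}(s\,\cdot)$, potential $s^2a(s\,\cdot)$ and parameter $\mu/s$. The associated normalized function is $s^mv(s\,\cdot)$, so Proposition 4.1 applies on $B_1$.

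By Harnack's inequality, the convergence extends to $\mathbb R^n\setminus\{0\}$. The limit $G$ is nonnegative and harmonic there. The theorems of Bôcher and Liouville, together with (a), give $G=r^{2-n}+b$ for a constant $b$. The maximality of $s$ forces $b=1$. Then (4.3) contradicts (c). ∎

## 5. Compactness

### 5.1. Proof of Theorem A

Suppose that $\max u_k\to\infty$. Rescaling at a maximum point and using (T1) shows that $\tau\to0$.

**Selection of points.** We use a standard procedure of Schoen, in the form given by Druet and Hebey (see [H]). Start with a set $\mathcal S_k$ consisting of one global maximum point. Among the critical points $x$ of $u_k$ with $\operatorname{dist}(x,\mathcal S_k)^\beta u_k(x)\ge1$, add one at which $u_k$ is largest. Repeat until none is left. The process stops after finitely many steps, and
$$\operatorname{dist}(x,y)^\beta u_k(x)\ge1\quad(x\ne y\in\mathcal S_k),\qquad\operatorname{dist}(\cdot,\mathcal S_k)^\beta u_k\le C\quad\text{on }M.\tag{5.1}$$
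The first bound holds by construction. If the second failed, rescaling at a maximum point of its left side would give the limit $U_1$. The strict maximum of $U_1$ would produce another admissible critical point, which is impossible.

**The points stay apart.** Suppose that the least distance $\delta_k$ between points of $\mathcal S_k$ tends to 0, and that it is attained at $x_k,y_k$. Let
$$\hat u_k(x)=\delta_k^\beta u_k(\exp_{x_k}\delta_kx).$$
The rescaled sets $\mathcal S_k$ converge locally to a 1-separated set $\mathcal S\subset\mathbb R^n$. It contains 0 and a unit vector $y$, the limit of the rescaled $y_k$. By (5.1), $\hat u_k$ is locally bounded off $\mathcal S$.

If $\hat u_k$ is unbounded near a point of $\mathcal S$, it has an isolated blow-up there in the dilated coordinates (T3). After dilation, the conformal factors tend to 1 and the changes of coordinates tend to Euclidean isometries. So they do not affect the limits below.

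If $\hat u_k$ were locally bounded on $\mathbb R^n$, its limit would be a bubble with the two critical points 0 and $y$. This is impossible, so $\hat u_k$ blows up somewhere. By Proposition 4.2 and Harnack's inequality, $\hat u_k\to0$ locally uniformly off $\mathcal S$. Since $\hat u_k\ge1$ at the rescaled points $x_k$ and $y_k$, Harnack's inequality shows that it blows up at both 0 and $y$.

Let $\mu,\mu'$ be the two blow-up parameters. By symmetry, assume $\mu\le\mu'$. Then $\mu^{\beta-2m}\hat u_k\to G$, a positive harmonic function on $\mathbb R^n\setminus\mathcal S$. Since $\mu^{\beta-2m}\ge(\mu')^{\beta-2m}$, conclusion (a) at $y$ shows that $G$ has a pole at $y$.

By Bôcher's theorem and (a), $G-r^{2-n}$ is harmonic near 0. It is also superharmonic on $\mathbb R^n$, not identically zero, and has nonnegative lower limit at infinity. So it is positive at 0. By (4.3), this contradicts (c).

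**The limit on $M$.** It follows that $\mathcal S_k$ converges to a finite set $\mathcal S$. The global maximum points $x_k\to x_0$ give an isolated blow-up. By conformal covariance we may assume $g=g_{x_0}$.

By Proposition 4.2 and Harnack's inequality, $\mu^{\beta-2m}u_k$ converges on $M\setminus\mathcal S$ to a positive solution $G$ of $L_gG=a_\infty G$. At $x_0$ it satisfies (a)–(c) and $G\le2r^{2-n}$.

Let $\Gamma>0$ be the Green function of $L_g$, and put $G_0=(n-2)\omega\,\Gamma(\cdot,x_0)$. An isolated singularity of a positive solution of this linear equation carries a nonnegative Dirac mass. Hence
$$G=\alpha G_0+\Psi,\qquad\Psi=\int_M\Gamma(\cdot,y)a_\infty(y)G(y)\,dv_g(y)+\sum_{y\in\mathcal S\setminus\{x_0\}}\alpha_y\Gamma(\cdot,y),$$
with $\alpha,\alpha_y\ge0$.

Since $a_\infty\ge0$, (b) forces $a_\infty=o(r^{n-4})$. Indeed, a lowest nonzero Taylor term of degree at most $n-4$ would be nonnegative and would make the integral in (b) diverge. So $a_\infty G=o(r^{-2})$, and $a_\infty G\,r^{2-n}$ is integrable near $x_0$.

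Now split the integral defining $\Psi(x)$. The ball $B_{|x|/2}(x)$ contributes $o(1)$ as $x\to x_0$, and dominated convergence applies to the rest. Thus $\Psi$ is continuous at $x_0$. Scaled elliptic estimates give $r|\nabla\Psi|\to0$, and (a) gives $\alpha=1$.

**The mass.** By (b), $h=O(r^{d+1})$, so $L_gr^{2-n}=O(r^{d+1-n})$ away from 0. The Green representation and Schauder estimates give
$$G_0=r^{2-n}(1+\phi),\qquad|\nabla^i\phi|\le Cr^{m+1/4-i}\quad(i\le2).$$
In the inverted coordinates $x/r^2$, the scalar-flat metric $\hat g=G_0^{p-1}g$ has matrix $(1+\phi)^{p-1}\exp h$. It is therefore asymptotically flat of order $m+\frac14$.

In the ADM flux integral, the quadratic terms vanish in the limit. The term linear in $h$ vanishes in the limit by (1.2). The term linear in $\phi$ shows that the mass is a positive multiple of
$$\mathfrak m=\lim_{r\to0}r^{3-n}\bar\phi'(r).$$
Apply (4.3) with $\psi=r^{2-n}\phi+\Psi$. This gives
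$$\lim_{\rho\to0}P(\rho,G)=-m\omega\big(\mathfrak m+2m\Psi(x_0)\big).$$
By (c), this limit is nonnegative. But $\Psi(x_0)\ge0$, and $\mathfrak m\ge0$ by (T5). So both vanish.

From $\Psi(x_0)=0$ we get $a_\infty\equiv0$. From $\mathfrak m=0$ we get that $\hat g$ is Euclidean, so $(M,g)$ is conformal to the round sphere. ∎

### 5.2. Proof of Theorem C

Let $n\ge7$. We repeat the argument with $\ell=d=2$.

Lemma 2.2 holds with $\ell=2$. Indeed, $D=1$ and $2D<n-4$, the moments $M_0,M_1$ are positive, and a linear polynomial that is nonnegative on $[0,\infty)$ has nonnegative coefficients. Lemma 3.1 holds with $d=2$, since type 3 does not occur. Also (3.1) holds, since $I_2\asymp\mu^4$.

Every isolated blow-up used above is the dilation of a chart (T3) by factors $0<s_k\le1$. Since the Weyl tensor vanishes nowhere,
$$|H_2|\asymp s_k^2,\qquad|\partial^i(h-H_2)|\le Cs_k^3r^{3-i}\quad(i\le2),\qquad\operatorname*{osc}_{B_{R_0\mu}}\nabla^2a=o(s_k^4).$$
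So (4.4) holds with $\eta=r\sigma$. The error in (4.11) is $o(s_k^4\mu^4)=o(E)$.

These are the only places where the proof of Proposition 4.1 uses the values of $d$ and $\ell$ or the bound on $n$. Hence Propositions 4.1 and 4.2 remain valid for these blow-ups, and the points of $\mathcal S_k$ stay apart. Conclusion (b) at the global maximum points now gives $\mathrm{Weyl}_g(x_0)=0$, a contradiction. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** For $n\ge5$ there is a smooth radial function $\Phi\ge0$ on $\mathbb R^n$ such that
$$J(t,\xi)=\int_{\mathbb R^n}\Phi(y)\,U_t(y-\xi)^2\,dy$$
has a nondegenerate critical point at $(1,0)$. One can take $\Phi$ compactly supported. If $n\ge15$, one can instead take $\Phi$ to be a polynomial of degree 8.

*Proof.* Consider the following linear functionals of $\Phi$, evaluated at $(1,0)$:
$$l_1=\partial_tJ=2\int\Phi U_1Z_1,\qquad l_2=(t\partial_t)^2J,\qquad l_3=\Delta_\xi J=\int\Phi\,\Delta(U_1^2)=\int U_1^2\,\Delta\Phi.$$
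By radial symmetry, we need $l_1=0$ and $l_2l_3\ne0$.

It suffices to find a normed space of radial functions with two properties:

* $l_1$ takes both signs on an open convex cone $\mathcal C$ of nonnegative functions;
* neither $l_2$ nor $l_3$ is a multiple of $l_1$.

Indeed, $\mathcal C\cap\ker l_1$ is then a nonempty open subset of $\ker l_1$, and two proper hyperplanes cannot cover it.

*Polynomials.* Take the polynomials of degree at most 4 in $r^2$. Let $\mathcal C$ consist of the positive ones whose $r^8$ coefficient is positive. For $n\ge15$, Lemma 2.1 and $M_0>0$ show that $l_1$ takes both signs on $\overline{\mathcal C}$, hence on $\mathcal C$. The second property follows from
$$l_2(r^{2k})=(2k+2)\,l_1(r^{2k})\ne0,\qquad l_3(1)=0\ne l_3(r^2).$$

*Compact support.* Fix a smooth radial $\chi_0$ that is positive in $B_2$ and zero outside. Take the functions $\chi_0\psi$ with $\psi$ smooth and radial on $\overline B_2$, normed by $\sup|\psi|$. Let $\mathcal C=\{\psi>0\}$. The density of $l_1$ changes sign at $r=1$. The densities of $l_2$ and $l_3$ do not vanish there, because
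$$U_t^2\big|_{r=1}=(t+t^{-1})^{-2m},\qquad\Delta(U_1^2)=2(n-2)\frac{(n-2)r^2-n}{(1+r^2)^n}.\qquad∎$$

We use the polynomial $\Phi$ if $n\ge15$, and the compactly supported one otherwise.

After a conformal change and after shrinking $\Omega$, assume that $g$ is Euclidean on $\Omega$. Give $H^1(M)$ the norm $\|u\|^2=\int uL_gu$. Let $\lambda_1>0$ be the first eigenvalue of $L_g$.

Fix a ball $B\Subset\Omega$ and an integer $N\ge1$. Choose distinct points $x_1,\dots,x_N\in B$. Choose cutoffs $0\le\chi_i\le1$ with disjoint supports in $B$ and with $\chi_i=1$ near $x_i$. Set
$$\delta=\mu^{n-2}|\log\mu|,\qquad a_\mu=\delta\mu^{-2}\sum_{i=1}^N\chi_i\,\Phi\Big(\frac{x-x_i}\mu\Big)\ge0.$$
Then
$$\|a_\mu\|_{C^s}\le C_s|\log\mu|\cdot\begin{cases}\mu^{n-12}&\text{if }n\ge15,\\ \mu^{n-4-s}&\text{if }5\le n\le14.\end{cases}\tag{6.1}$$
The first case holds for every $s$, because $\mu^8\Phi(\cdot/\mu)$ is a polynomial with bounded coefficients.

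**Proposition 6.2.** The following holds for all sufficiently small $\mu$. Let $\varepsilon\in[1/N,1]$, and let $b$ be a Hölder continuous function with $|b|\le\lambda_1/2$ and $b=0$ on $B$. Then
$$L_gu-(b+\varepsilon a_\mu)u=Ku^p$$
has a positive solution with $\int u^{p+1}\ge\frac N2\int_{\mathbb R^n}U_1^{p+1}$.

*Proof.* All estimates below are uniform in $b$ and $\varepsilon$. Let $\zeta=(t_i,\xi_i)_{i\le N}$ range over a small closed ball $\mathcal D$ about $(1,0)^N$, chosen so that $\sum_iJ(t_i,\xi_i)$ has no other critical point in $\mathcal D$. Put
$$W=\sum_i\chi_i\,U_{\mu t_i}(\cdot-x_i-\mu\xi_i),\qquad W_\alpha=\partial W/\partial\zeta_\alpha,$$
$$\mathcal E(u)=L_gu-(b+\varepsilon a_\mu)u-Ku_+^p\in H^{-1}(M).$$
We have $|W_\alpha|\le CW$, and the Gram matrix of the $W_\alpha$ converges to a positive definite matrix. Let $\mathcal H$ be the orthogonal complement of their span.

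*The error.* Since $bW=0$, we have $\mathcal E(W)=-\varepsilon a_\mu W+\mathcal R$. Here $\mathcal R$ is supported a fixed distance away from the $x_i$, and $|\mathcal R|+|\partial_\zeta\mathcal R|\le C\mu^m$. By dominated convergence,
$$\delta^{-1}\int a_\mu W^2\to\sum_iJ(t_i,\xi_i)\quad\text{in }C^1(\mathcal D).\tag{6.2}$$
Thus $\|a_\mu W\|_2^2\le\|a_\mu\|_\infty\int a_\mu W^2=o(\delta)$. Since also $\mu^{2m}=o(\delta)$,
$$\|\mathcal E(W)\|_{H^{-1}}+\|\mathcal E'(W)W_\alpha\|_{H^{-1}}=o(\sqrt\delta).\tag{6.3}$$

*Invertibility.* We claim that $\mathcal E'(W):\mathcal H\to\mathcal H^*$ has a uniformly bounded inverse for small $\mu$. It is Fredholm of index zero. So if the claim fails, there are $\mu\to0$ and $\phi\in\mathcal H$ with $\|\phi\|=1$ and $\mathcal E'(W)\phi\to0$ in $\mathcal H^*$.

By symmetry and (6.3), this convergence also holds in $H^{-1}$. The weak limit of $\phi$, rescaled at any one bubble, lies in the kernel described in (T2) and is orthogonal to it. So this limit vanishes, and $\int W^{p-1}\phi^2\to0$. Then $\langle\mathcal E'(W)\phi,\phi\rangle\ge\frac12-o(1)$, a contradiction.

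*Reduction.* The map $\mathcal E'$ is uniformly continuous on bounded sets. The contraction principle therefore gives $\phi\in\mathcal H$, continuous in $\zeta$, such that $\mathcal E(W+\phi)$ vanishes on $\mathcal H$ and $\|\phi\|=o(\sqrt\delta)$.

We have the pointwise bound
$$W\,\big|(W+\phi)_+^p-W^p-pW^{p-1}\phi\big|\le C\big(W^{p-1}\phi^2+|\phi|^{p+1}\big).$$
Together with $|W_\alpha|\le CW$, (6.2) and (6.3), it yields
$$\langle\mathcal E(W+\phi),W_\alpha\rangle=\langle\mathcal E(W),W_\alpha\rangle+o(\delta)=-\frac{\varepsilon\delta}2\Big(\partial_{\zeta_\alpha}\sum_iJ(t_i,\xi_i)+o(1)\Big).$$
By Lemma 6.1 and the Brouwer degree, all these quantities vanish at some $\zeta\in\mathcal D$. For this $\zeta$, the function $u=W+\phi$ solves $\mathcal E(u)=0$.

Testing with $u_-$ gives $u\ge0$. Elliptic regularity and the strong maximum principle show that $u$ is a positive classical solution. Finally, $\int u^{p+1}\to N\int U_1^{p+1}$ as $\mu\to0$. ∎

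To finish, choose balls $B^{(N)}$, $N\ge1$, with disjoint closures in a compact subset of $\Omega$. In $B^{(N)}$ take $a^{(N)}=a_{\mu_N}$ with $N$ points. By (6.1), we can choose $\mu_N$ so small that Proposition 6.2 applies and
$$\|a^{(N)}\|_{C^{s_N}}\le2^{-N}\min(1,\lambda_1/2).$$
Here $s_N=N$ if $n\ge15$, and $s_N=n-4-1/N$ otherwise.

Then $a=\sum_Na^{(N)}$ is nonnegative and has the stated regularity. Given $\varepsilon\in(0,1]$ and $N\ge1/\varepsilon$, apply Proposition 6.2 in $B^{(N)}$ with $b=\varepsilon(a-a^{(N)})$. This gives a positive solution $u_N$ of $L_gu-\varepsilon au=Ku^p$ with $\int u_N^{p+1}\ge\frac N2\int U_1^{p+1}$. Theorem B follows. ∎

The Corollary follows from Theorem A and from Theorem B applied, for example, to $\mathbb{RP}^n$. By taking $\varepsilon\to0$, the counterexamples can be chosen with $a_k\to0$.
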